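# The generic Dry Ten Martini problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any irrational frequency. We prove that for a Baire generic real analytic sampling function, the one-frequency Schrödinger, Jacobi or CMV operator has all the gaps allowed by the Gap Labelling Theorem. There is no smallness assumption, no arithmetic condition, and no condition on the Lyapunov exponent or the acceleration. The same holds in $C^r$ for every $r\in\mathbb N\cup\{\infty\}$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and fix an irrational $\alpha\in(0,1)$. We consider the Jacobi operators
$$(J_{a,b}u)_n=a(x+n\alpha)u_{n+1}+b(x+n\alpha)u_n+a(x+(n-1)\alpha)u_{n-1},$$
which are Schrödinger operators when $a\equiv1$. We also consider the extended CMV matrices $\mathcal E_{f,g}$ with Verblunsky coefficients $f(x+n\alpha)e^{ig(x+n\alpha)}$.

On each spectral gap, the rotation number of the transfer cocycle (normalized as in §2) equals $k\alpha$ mod 1 for an integer $k$, the *label* of the gap [JM, GJ]. The set of sampling functions for which a given label occurs is open. Li, Damanik and Zhou [LDZ] single out "the much harder question" of whether it is dense. We answer this question for one frequency.

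Write $C^\omega_h(\mathbb T,\mathbb R)$ for the Banach space of real functions with a bounded holomorphic extension to $|\operatorname{Im}z|<h$.

**Theorem A.** *Let $\alpha$ be irrational. Let $\mathcal X$ be $C^\omega_h(\mathbb T,\mathbb R)$ with $h>0$, or $C^r(\mathbb T,\mathbb R)$ with $r\in\mathbb N\cup\{\infty\}$.*

1. *For every real analytic $a>0$ and every $k\ne0$, the set of $b\in\mathcal X$ for which $J_{a,b}$ has an open gap with label $k$ is open and dense.*
2. *For every real analytic $f:\mathbb T\to\mathbb D$ with $f\not\equiv0$ and every $k\in\mathbb Z$, the set of $g\in\mathcal X$ for which $\mathcal E_{f,g}$ has an open gap with label $k$ is open and dense.*

*In particular, all gaps are open for a dense $G_\delta$ set of sampling functions in $\mathcal X$.*

### Earlier results

- **Special potentials.** The almost Mathieu operator has Cantor spectrum [AJ1], and all its gaps are open at noncritical coupling [AYZ]. For critical coupling see [BF] and the work of Avila–You–Zhou cited in [GJY]. Gap opening has been extended to Type I energies [LXZ, Ge2].
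- **Generic analytic functions, zero Lyapunov exponent.** Small functions and Diophantine frequencies are treated in [E, PS, P], and in [LDZ] for CMV matrices with constant $f$. Damanik and Li [DL] treat the whole subcritical region for Diophantine $\alpha$. They also report an extension to Liouville $\alpha$, for Schrödinger operators, by Li and Zhou.
- **Generic continuous functions.** All gaps are open $C^0$-generically [ABD, DL].
- **Positive Lyapunov exponent.** Gaps are dense for almost every $\alpha$ [GS], for Diophantine $\alpha$ [HSY], and for every irrational $\alpha$ [GJY]. These results do not say which labels occur.

The main new case is that of positive Lyapunov exponent with arbitrary acceleration. There, gaps do collapse, and on large sets. Li, Wang, Wang and Zhou [LWWZ] show that for Diophantine $\alpha$ the analytic potentials with infinitely many collapsed gaps form a non-shy set. So Baire genericity in Theorem A cannot be replaced by prevalence. With several frequencies, the spectrum at large coupling can be an interval [GSV].

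### The cocycle theorem

Let $A:\mathbb T\to SL(2,\mathbb R)$ be real analytic and homotopic to a constant. Assume one of the following:

- **(H1)** $X=\begin{pmatrix}0&0\\1&0\end{pmatrix}$, and $A(x)$ never preserves the vertical line.
- **(H2)** $X=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$, and $A$ is not $SO(2)$-valued.

Let $\|\cdot\|_{\mathbb T}$ be the distance to $\mathbb Z$. For a trigonometric polynomial $w$ put
$$A^w=Ae^{wX},\qquad |w|_h=|\hat w_0|+\sum_{n\ne0}\frac{|\hat w_n|e^{2\pi h|n|}}{\|n\alpha\|_{\mathbb T}}.$$
For real $w$, the cocycle $A^w$ satisfies the same hypothesis as $A$. Write $N$ for the rotation number.

**Theorem B.** *Suppose $N(A)=k\alpha$ mod 1. For all $h,\delta>0$ there is a real trigonometric polynomial $w$ with $|w|_h<\delta$ such that $A^w$ is uniformly hyperbolic and $N(A^w)=k\alpha$ mod 1.*

*Proof of Theorem A.* We use two standard facts (see [DL, §§2–3]). The resolvent set consists of the spectral parameters at which the cocycle is uniformly hyperbolic. The rotation number takes every value in $\mathbb R/\mathbb Z$ as the spectral parameter varies.

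Uniform hyperbolicity is an open condition under which $N$ is locally constant, so the sets in Theorem A are open. To prove density, we may start from an analytic sampling function and a spectral parameter with $N=k\alpha$.

The Jacobi cocycle $A=\frac1a\begin{pmatrix}E-b&-1\\a^2&0\end{pmatrix}$ satisfies (H1), and $A^w$ is the cocycle of $J_{a,b+w}$. This proves (1).

Put $R_t=\operatorname{diag}(e^{it/2},e^{-it/2})$. The Szegő cocycle at $e^{i\theta}$ is
$$S=(1-|f|^2)^{-1/2}\begin{pmatrix}1&-\bar fe^{-ig}\\-fe^{ig}&1\end{pmatrix}R_\theta .$$
Under the isomorphism $SU(1,1)\cong SL(2,\mathbb R)$, the $R_t$ become rotations and $S$ satisfies (H2). Replace $(g,\theta)$ by $(g+\gamma,\theta+t)$ and conjugate by $R_{-\gamma(x-\alpha)}$. The result is $SR_{t+\gamma-\gamma(\cdot-\alpha)}$. The equation $t+\gamma-\gamma(\cdot-\alpha)=\pm2w$ has a solution with $|t|+\sup_{|\operatorname{Im}z|<h}|\gamma|\le C|w|_h$. This proves (2). ∎

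**Corollary C.** *Over every irrational rotation of $\mathbb T$, uniform hyperbolicity is dense among analytic, and among $C^r$, $SL(2,\mathbb R)$ cocycles homotopic to a constant.*

*Proof.* We may assume that $A$ is analytic and satisfies (H2). If $t\mapsto N(Ae^{tX})$ is constant near $0$, then $A$ is uniformly hyperbolic [ABD, Proposition C.1]. Otherwise this function takes values in $\alpha\mathbb Z+\mathbb Z$ for arbitrarily small $t$, and Theorem B applies. ∎

### Method

Suppose the Lyapunov exponent is positive. At a suitable finite scale, hyperbolicity fails only near finitely many critical points $c_j$, where the stable and unstable directions meet. We show that:

- the $c_j$ can be made simple, and moved independently, by very small analytic perturbations;
- the rotation number is, up to an exponentially small error, a multiple of $\alpha$ plus a signed sum of the $c_j$;
- keeping this sum fixed, all the $c_j$ can be brought into exact resonance in pairs of opposite sign, which removes them.

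Critical points are used in this way by Young [Y] and Wang–Zhang [WZ]. The idea that resonances create gaps goes back to Sinai [S] and Goldstein–Schlag [GS].

When the exponent is zero we adapt known ideas, with complete proofs. Section 6 follows Avila's indefiniteness argument [A1]. Section 7 follows the duality approach to almost reducibility [AJ2, Ge1, HS] (see also [A2]) and the gap opening arguments of [MP, AYZ].

## 2. Conventions

Write $e(x)=e^{2\pi ix}$. For a cocycle $B$, put $B_n(x)=B(x+(n-1)\alpha)\cdots B(x)$ and $B_{-n}(x)=B_n(x-n\alpha)^{-1}$. The Lyapunov exponent is $L(B)=\inf_n\frac1n\int\log\|B_n\|$. We call $B$ *uniformly hyperbolic* if $\|B_n(x)\|$ grows exponentially, uniformly in $x$. By Furman's theorem [F],
$$\sup_x\|B_n(x)\|\le e^{nL(B)+o(n)}$$
for every continuous $SL(2,\mathbb C)$-valued $B$.

We identify the line of angle $\pi t$ with $t\in\mathbb R/\mathbb Z$. For $B$ homotopic to a constant, $N(B)$ is the fibered rotation number of the action on lines. It is continuous in $B$ and monotone in the lifted action. If $Z:\mathbb T\to PSL(2,\mathbb R)$ has degree $j$ in this action, then $N(B)=N(Z(\cdot+\alpha)^{-1}BZ)+j\alpha$. Near $A$ we fix a real-valued continuous branch of $N$.

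A *denominator* is a continued fraction denominator of $\alpha$. If $p<Q$ are consecutive denominators, then $1/(2Q)\le\|p\alpha\|_{\mathbb T}\le1/Q$. Any $Q$ consecutive points of an orbit are $1/(2Q)$-separated and come within $2/Q$ of every point of $\mathbb T$.

**Asymptotic language.** Let $q=q_\nu$ be the sequence of denominators. All objects other than $\alpha,A,X,k,h$ may depend on $\nu$, unless they are called *fixed*. Constants $C,c>0$ are fixed.

To avoid passing repeatedly to subsequences, we take all limits along one nonprincipal ultrafilter, and assert statements for a set of $\nu$ in that ultrafilter. Every real sequence then has a limit in $[-\infty,\infty]$.

A *scale* is a sequence of integers $\ell\to\infty$. At scale $\ell$, a quantity $a$ is

- *moderate* if $|a|\le e^{o(\ell)}$;
- *negligible* if $|a|\le e^{-c\ell}$ for some fixed $c>0$;
- *appreciable* if it is not negligible, that is, if $1/a$ is moderate.

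We write $a\approx b$ if $a-b$ is negligible. Three elementary principles will be used throughout.

1. An estimate of one of these kinds that holds for every sequence of points in given sets holds uniformly on those sets. (Choose a nearly worst point for each $\nu$.)
2. A property that holds for each small fixed $\varepsilon>0$ also holds for some $\varepsilon=\varepsilon_\nu\to0$, by a diagonal argument.
3. If a function is negligible on an interval of appreciable length and has moderate second derivative, then its derivative is negligible. We call this *interpolation*.

## 3. Critical systems

In §§3–5 we prove Theorem B when $L:=L(A)>0$. A *perturbation* is a cocycle $B=A^w$ with $w$ real and $|w|_h\to0$. We must find a uniformly hyperbolic perturbation with rotation number $k\alpha$.

For fixed $\eta>0$, the bound $\sup\|A_n\|<e^{(L+\eta)n}$ holds for some fixed $n$, and it is an open condition. Hence, at any scale $\ell$,
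$$\|B_n(z)\|\le e^{Ln+o(n+\ell)}\qquad(n\ge0,\ \operatorname{Im}z\to0).\tag{3.1}$$
This also holds for complex $w$ with $|w|_h\to0$.

### Regular segments

The *segment $[m,n]$ at $x$* is the orbit piece $x+m\alpha,\dots,x+n\alpha$. If $n-m=O(\ell)$, we call it *regular* when $e^{-L(n-m)}\|B_{n-m}(x+m\alpha)\|$ is appreciable.

For a matrix $T$ with $\|T\|>1$, let $S(T)$ be its most contracted line, and let $U(T)=S(T^{-1})$. The singular value decomposition gives, for unit vectors $\psi$,
$$|\sin\angle(T\psi,U(T))|\le\frac1{\|T\|\,|T\psi|},\tag{3.2}$$
$$\frac{\|T_2T_1\|}{\|T_2\|\|T_1\|}=|\sin\angle(U(T_1),S(T_2))|+O(\|T_1\|^{-2}+\|T_2\|^{-2}).\tag{3.3}$$
Put $U(x)=U(B_\ell(x-\ell\alpha))$ and $S(x)=S(B_\ell(x))$. From (3.1)–(3.3) we get the following.

**(R1)** Subsegments of regular segments are regular. Moving the endpoints by $o(\ell)$ does not affect regularity.

**(R2)** Regular segments of length $\ge c\ell$ that end at the same point have the same line $U$, up to a negligible error. The same holds for $S$ and starting points. Two adjacent segments of this kind have a regular union exactly when $U$ and $S$ make an appreciable angle at the common point. Consequently, two regular segments that overlap in length $\ge c\ell$ have a regular union.

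**(R3)** By Cauchy estimates on discs of radius $1/\ell$, the matrices $e^{-Ln}B_n$ with $0\le n=O(\ell)$ have moderate derivatives of each fixed order, in $x$ and in $w$. So regularity persists in a neighbourhood of appreciable size. For regular segments of length $\ge c\ell$, the lines $U$ and $S$ have moderate derivatives.

**Definition.** A *critical system* for $B$ at scale $\ell$ is a list $c_1,\dots,c_M\in\mathbb T$, with $M\ge0$ fixed, that satisfies (C1) and (C2) below. A segment is *$\varrho$-free* if its interior points are at distance $\ge\varrho$ from all the $c_j$. It is *free* if this holds for some appreciable $\varrho$.

- **(C1)** The points $c_j+n\alpha$, for $1\le j\le M$ and $|n|\le4\ell$, are at appreciable distances from one another.
- **(C2)** Every free segment of length $\le4\ell$ is regular.

These conditions imply that $U$ and $S$ are defined near each $c_j$. The system is *simple* if, for every $j$, $U(c_j)\approx S(c_j)$ and $(U-S)'(c_j)$ is appreciable. The sign of this derivative is denoted $s_j$.

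**Lemma 3.1.** *Let $B$ have a critical system. Let $[0,n]$ at $x$ be free, with $n\ge\ell$. Let $\psi_0$ be a unit vector at an appreciable angle from $S(x)$, and put $\psi_i=B_i(x)\psi_0$. Then*
$$|\psi_j|\ge e^{L(j-i)-o(j-i+\ell)}|\psi_i|\qquad(0\le i\le j\le n),$$
*and the line of $\psi_j$ is $\approx U(x+j\alpha)$ for $j\ge\ell$.*

*Suppose also that $n$ is moderate and that the hypotheses hold, with the same $\psi_0$, for $x$ in an interval of appreciable length. Then this approximation holds in $C^1$, and $(\log|\psi_n|)'$ is moderate. The same statements hold with time reversed.*

*Proof.* For $\ell\le j\le\min(n,2\ell)$, (C2) and (R2) give $|\psi_j|=e^{Lj+o(\ell)}$. By (3.1) the same holds for smaller $j$. By (3.2), the line of $\psi_j$ is $\approx U(x+j\alpha)$ for $\ell\le j\le\min(n,2\ell)$.

At the points $x+j\alpha$ with $\ell\le j\le n-\ell$, the angle between $U$ and $S$ is uniformly appreciable. So we can restart the argument at $j=\ell,2\ell,\dots$ with the same bounds. This proves the first part.

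The lines $t_i$ of $\psi_i$ satisfy $t_{i+1}=\Phi(x+i\alpha,t_i)$, where $\Phi$ has bounded first and second derivatives and $\partial_t\Phi=|\psi_i|^2/|\psi_{i+1}|^2$. Products of consecutive such factors equal $|\psi_i|^2/|\psi_j|^2$, which is moderate. Differentiating the recursion twice shows that $t_j'$ and $t_j''$ are moderate. Hence $(\log|\psi_n|)'$ is moderate, and interpolation gives the $C^1$ approximation. ∎

In particular, **a perturbation with an empty critical system is uniformly hyperbolic.**

Now let the system be simple. Near $c_j$, describe lines by their slopes in a positively oriented orthonormal frame whose first vector spans $U(c_j)$. Let $u_j(x)$ and $v_j(x)$ be the slopes of $U(x)$ and $S(x)$. By (R3) there are appreciable $\varrho_0,\lambda>0$ such that
$$|u_j|,|v_j|\le\tfrac1{10},\qquad s_j(u_j-v_j)'\ge2\lambda\qquad\text{for }|x-c_j|\le\varrho_0.\tag{3.4}$$

**Lemma 3.2.** *Let $n\ge\ell$ be moderate, and let $I$ be an interval of appreciable length. Suppose that $I$ lies within $\varrho_0$ of $c_i$, that $I+n\alpha$ lies within $\varrho_0$ of $c_j$, and that $[0,n]$ is free at every $x\in I$. Then $B_n(x)$ acts on slopes by*
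$$t\mapsto u(x)-\frac{a(x)^2}{t-v(x)},\tag{3.5}$$
*where $u\approx u_j(\cdot+n\alpha)$, $v\approx v_i$ and $a\approx0$ in $C^1(I)$, and $a\ge e^{-Cn}$.*

*Proof.* Let $T$ be the matrix of $B_n(x)$ in the two frames. Then (3.5) holds with $u=T(\infty)$, $v=T^{-1}(\infty)$ and $a=1/|T_{12}|$. Apply Lemma 3.1 to the vertical vector, forwards and backwards. ∎

### The rotation number

**Lemma 3.3.** *For any critical system there are integers $\kappa,m_1,\dots,m_M$, of absolute value at most $C_*\ell$, such that $\sum m_j=0$ and*
$$N(B)\approx\kappa\alpha-\sum_jm_jc_j\pmod1.$$
*The constant $C_*$ depends only on $A,X,h$. If the system is simple, then $m_j=s_j$. If $M=0$, then $N(B)=\kappa\alpha$ mod 1 exactly.*

*Proof.* Let $\varrho$ be appreciable and much smaller than the distances in (C1). Put $W_j=[c_j-\varrho,c_j+\varrho]$ and $W=\bigcup W_j$.

*An almost invariant section.* For $y\in W$ put $U_2(y)=U(B_{2\ell}(y-2\ell\alpha))$. Define $u_0(y+i\alpha)=B_i(y)U_2(y)$ for $y\in W$ and $1\le i\le\ell$. At all other points put $u_0=U$.

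At an endpoint $y$ of $W_j$, the segment $[-2\ell,\ell]$ is free. By Lemma 3.1, the jumps of $u_0$ are therefore negligible. So $u_0\approx u$ for a continuous map $u$ from $\mathbb T$ to the projective line. By the definition of $u_0$ and Lemma 3.1,
$$B(x)u(x)\approx u(x+\alpha)\qquad\text{for }x\notin W+\ell\alpha.\tag{3.6}$$
Let $\kappa$ be the degree of $u$, and let $\tilde u$ be a lift.

*Bound on the degree.* Let $e_1,e_2$ be the standard basis. Each $u(x)$ is negligibly close to one of the four lines $B_n(x-n\alpha)e_b$, with $n\in\{\ell,3\ell\}$ and $b\in\{1,2\}$. Where $u_0=U$, this follows from (3.2). At $x=y+i\alpha$, (3.2) shows that one of the lines $B_{3\ell-i}(x-3\ell\alpha)e_b$ is within $e^{-4L\ell+o(\ell)}$ of $U_2(y)$, and $B_i(y)$ expands angles by at most $e^{2L\ell+o(\ell)}$.

Each of these four curves has total variation at most $C\ell$. Indeed, for a unit vector $\psi$, the function $\det(B_n(x-n\alpha)e_b,\psi)$ is bounded by $e^{C\ell}$ on a fixed strip. At $x=0$ its modulus is at least $e^{-C\ell}|\sin\vartheta|$, where $\vartheta$ is the angle between the two vectors. By Jensen's formula it has at most $C(\ell+\log|\sin\vartheta|^{-1})$ zeros on $\mathbb T$. Integrating over $\psi$ gives the bound.

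Thus $\mathbb T$ splits into $C\ell$ intervals, on each of which $u$ stays in a union of four arcs of length $1/10$. So $\tilde u$ oscillates by at most $C\ell$ on intervals of length 1. In particular $|\kappa|\le C\ell$.

*The defect.* Let $g(x)$ be the lift of $B(x)u(x)-u(x+\alpha)$ defined by $\tilde u$ and the lifted action. It is continuous, periodic and bounded by $C\ell$. By (3.6), it is negligibly close to an integer off $W+\ell\alpha$. Let $\bar g$ be the integer step function that takes these integer values and jumps only at the points $c_j+\ell\alpha$. Call its jumps $m_j$. Then $\sum m_j=0$ and $\int\bar g=-\sum m_jc_j$ mod 1.

If the system is simple and $\varrho$ is small, then $U_2(y)$ crosses $S(B_{\ell+1}(y))$ with total sign $s_j$ as $y$ traverses $W_j$. So $B_{\ell+1}(y)U_2(y)$ makes one turn of that sign relative to $U(y+(\ell+1)\alpha)$. Hence $m_j=s_j$.

*Conclusion.* Suppose $x+i\alpha\notin W$ for $-\ell\le i\le n$. By Lemma 3.1, the orbit of the line $U(x)$ stays negligibly close to $u$ for $n$ steps. Its lifted displacement is therefore
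$$\tilde u(x+n\alpha)-\tilde u(x)+\sum_{0\le i<n}\bar g(x+i\alpha)+o(1).$$
Displacements of different lines over the same point differ by less than 1. Visits to $W$ have frequency $2M\varrho$, and each contributes an error $O(\ell^2)$. Hence
$$N(B)=\kappa\alpha+\int\bar g+O(M\ell^2\varrho).$$
Since $\varrho$ is an arbitrarily small appreciable number, the distance from $N(B)$ to the finite set of values allowed in the statement is negligible. ∎

**Corollary 3.4.** *Let $B^\tau$ be a continuous family of perturbations on a connected parameter set.*

1. *If all $B^\tau$ have the same critical system, then $N(B^\tau)$ has negligible oscillation.*
2. *If they have simple critical systems $c(\tau)$ that depend continuously on $\tau$, then the signs $s_j$ are constant, and $N(B^\tau)+\sum s_jc_j(\tau)$ has negligible oscillation.*

*Proof.* The signs are continuous in $\tau$. In both cases, Lemma 3.3 covers the connected range mod 1 by $\ell^{O(1)}$ intervals of negligible length. ∎

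## 4. Finding and unfolding the critical points

In this section we work at scale $q$. A point $c$ (that is, a sequence of points) is *singular* if for no fixed $\sigma>0$ is the segment $[-\sigma q,\sigma q]$ at $c$ regular for $A$. Two points are *equivalent* if $c-c'\approx n\alpha$ mod 1 for some $n=o(q)$. By (R1) and (R3), a point equivalent to a singular point is singular.

At most one $n$ with $|n|<q/2$ satisfies $\|c-c'-n\alpha\|_{\mathbb T}<1/(4q)$. So for any finite set of inequivalent points there is a fixed $\sigma_0\in(0,\frac12)$ such that
$$\|c_i-c_j-n\alpha\|_{\mathbb T}\text{ is appreciable for }i\ne j,\ |n|\le\sigma_0q.\tag{4.1}$$

**Lemma 4.1.** *There are finitely many classes of singular points. For every small fixed $\sigma>0$, any representatives $c_1,\dots,c_M$ form a critical system for $A$ at scale $\ell=\lfloor\sigma q\rfloor$. Moreover $U(c_j)\approx S(c_j)$, and some derivative of $U-S$ of fixed order is appreciable at $c_j$.*

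*Proof.* Take any $M$ inequivalent singular points and $\sigma<\sigma_0/8$. Then (C1) holds. Put
$$F(z)=e^{-8L\ell}\operatorname{tr}\big(A_{4\ell}(z)^{\mathsf T}A_{4\ell}(z)\big).$$
By Jensen's formula, $F$ has at most $C_0\ell$ zeros per period in a fixed strip, where $C_0$ depends only on $A$.

Divide $\mathbb T$ into $q$ equal intervals $I$, and let $D_I$ be the concentric discs of radius $4/q$. On these discs $F$ is moderate, and $\int_{\mathbb T}\log F\ge0$. So all but $o(q)$ of the intervals satisfy $\max_IF\ge\eta_0$, for one appreciable $\eta_0$. Call such an interval *good* if $D_I$ contains at most $R$ zeros, where $R$ is a fixed integer greater than $30C_0$. At most $9C_0\ell/R+o(q)$ intervals are not good.

If $I$ is good, divide $F$ by its Blaschke product in $D_I$ and apply Harnack's inequality. This gives
$$|F(x)|\ge e^{-o(q)}\prod_{\zeta\in D_I,\ F(\zeta)=0}|x-\zeta|\qquad\text{for }\operatorname{dist}(x,I)\le1/q.\tag{4.2}$$

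By (R1), $F$ is negligible at the points $c_j-i\alpha$ with $\ell\le i\le3\ell$. For each $j$, an interval contains at most three of these points, so at least $\ell$ of them lie in good intervals. By (4.2), each of those is negligibly close to a zero of $F$. By (C1) these zeros are distinct. Hence $M\le C_0$.

Now take a maximal inequivalent family, and let $[0,n]$ at $x$ be free with $n\le4\ell$. For fixed $t$ with $0<t<\lim n/q$, the point $x+\lfloor tq\rfloor\alpha$ is not equivalent to any $c_j$. So it is the centre of a regular segment of length comparable to $q$. By compactness and (R2), the segment $[\eta q,n-\eta q]$ is regular for every small fixed $\eta>0$. Letting $\eta\to0$ proves (C2).

Since $c_j$ is singular, (R2) gives $U(c_j)\approx S(c_j)$. Fix a small $\eta>0$, and apply (4.2) near a point $c_j-i\alpha$ that lies in a good interval. For one of the points $x=c_j+te^{-\eta q}$, $t=1,\dots,R+1$, we obtain
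$$\|A_{2\ell}(x-\ell\alpha)\|\ge e^{2L\ell-R\eta q/2-o(q)}.$$
By (3.3), $|U(x)-S(x)|\ge e^{-R\eta q}$. If all derivatives of $U-S$ of order $\le R$ were negligible at $c_j$, this would contradict Taylor's formula for small $\eta$. ∎

Fix $\sigma$ so small that also $(C_*+8)\sigma<\sigma_0$. We may assume that $\det(\psi,X\psi)$ is appreciable for unit vectors $\psi\in U(c_j)$. Under (H2) this is automatic. Under (H1) it holds after replacing $c_j$ by $c_j+\alpha$ if necessary.

Let $d_j\ge1$ be the least order of an appreciable derivative of $U-S$ at $c_j$, and put $d=\sum d_j$. Define
$$\mathbf u_j(z,w)=A^w_\ell(z-\ell\alpha)\mathbf a_j,\qquad\mathbf v_j(z,w)=A_\ell^w(z)^{-1}\mathbf b_j,\qquad\varphi_j=\det(\mathbf u_j,\mathbf v_j),$$
where $\mathbf a_j,\mathbf b_j$ are shortest real vectors for which $\mathbf u_j(c_j,0)$ and $\mathbf v_j(c_j,0)$ have length one.

The function $\varphi_j$ is holomorphic and moderate for $|z-c_j|\le1/q$ and $|w|_h\le1/q$. On a real neighbourhood of $(c_j,0)$ of appreciable size, the lengths of $\mathbf u_j$ and $\mathbf v_j$ lie in $[\frac12,2]$, and (3.2) gives
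$$\varphi_j\approx\pm|\mathbf u_j||\mathbf v_j|\sin\pi(U-S).\tag{4.3}$$
By interpolation this also holds for derivatives of fixed order. So the first appreciable Taylor coefficient of $\varphi_j(\cdot,0)$ at $c_j$ has order $d_j$.

**Lemma 4.2.** *There are real trigonometric polynomials $w_{j,b}$, for $1\le j\le M$ and $0\le b<d_j$, with moderate norms $|w_{j,b}|_h$, such that the $d\times d$ matrix*
$$\big(\partial_z^aD_w\varphi_i(c_i,0)[w_{j,b}]\big)_{(i,a),(j,b)},\qquad0\le a<d_i,$$
*has a moderate inverse.*

*Proof.* Differentiating the matrix product gives
$$D_w\varphi_i(z,0)[w]=\sum_{n=-\ell}^{\ell-1}w(z+n\alpha)\mu_{i,n}(z),\qquad\mu_{i,n}=\det(XA_n\mathbf u_i,A_n\mathbf v_i).$$
By our choice of $c_i$, the number $\mu_{i,0}(c_i)$ is appreciable.

For $n\ge0$, (3.1) gives $|A_n\mathbf v_i|\le e^{-Ln+o(q)}$. On a disc of appreciable radius about $c_i$, the vector $\mathbf u_i$ differs from a bounded multiple of $\mathbf v_i$ by $O(|\varphi_i|)$. The case $n<0$ is symmetric. So on this disc
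$$|\mu_{i,n}(z)|\le e^{o(q)}\big(e^{-2L|n|}+|z-c_i|^{d_i}\big)+e^{-cq}.\tag{4.4}$$

Let $\varepsilon\to0$ so slowly that $q$ and all moderate bounds obtained so far, including the inverse distances in (C1), are at most $e^{\varepsilon^2q}$. Then the derivatives of $\mu_{i,n}$ at $c_i$ of order $<d_i$ are at most $e^{C\varepsilon^2q}$. For $|n|>\varepsilon q$ they are at most $e^{-c\varepsilon q}$, by (4.4) and Cauchy's estimate on the circle of radius $e^{-L\varepsilon q/d_i}$.

Let $Y_j$ be the set of points $c_i+n\alpha$ within $\sqrt\varepsilon$ of $c_j$, where $|n|\le\varepsilon q$ and $(i,n)\ne(j,0)$. By equidistribution, $\#Y_j\le C\varepsilon^{3/2}q$ if $\varepsilon\to0$ slowly enough. The points coming from a single $c_i$ are $1/(2q)$-separated. By Stirling's formula,
$$\prod_{y\in Y_j}|\sin\pi(c_j-y)|^{-1}\le e^{C\Gamma},\qquad\Gamma=\varepsilon^{3/2}\log(1/\varepsilon)\,q.$$
Define
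$$w_{j,b}(x)=\sin^b\big(2\pi(x-c_j)\big)\,\cos^{2\lfloor\varepsilon^{1/3}q\rfloor}\big(\pi(x-c_j)\big)\prod_{y\in Y_j}\Big(\frac{\sin\pi(x-y)}{\sin\pi(c_j-y)}\Big)^{2d}.$$
This polynomial has degree $o(q)$, and its derivatives of order $0,\dots,d$ are bounded by $e^{C\Gamma}$ on $\mathbb T$. So $|w_{j,b}|_h$ is moderate. These derivatives vanish on $Y_j$. At distance greater than $\sqrt\varepsilon$ from $c_j$ they are at most $e^{C\Gamma-c\varepsilon^{4/3}q}$.

Thus, up to an error $e^{C\Gamma-c\varepsilon^{4/3}q}$, only the terms with $i=j$ and $n=0$ contribute to the matrix. These terms form a triangular matrix with diagonal entries $b!(2\pi)^b\mu_{j,0}(c_j)$, whose inverse has norm at most $e^{C\Gamma}$. Since $\Gamma=o(\varepsilon^{4/3}q)$, a Neumann series finishes the proof. ∎

Let $\mathcal O=\{j:d_j\text{ is odd}\}$.

**Proposition 4.3.** *There are an appreciable $r\in(0,1)$ and a continuous family of perturbations $B^\xi$, $\xi\in[-r,r]^{\mathcal O}$, such that $(c_j+\xi_j)_{j\in\mathcal O}$ is a simple critical system for $B^\xi$ and $N(B^0)\approx N(A)$.*

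*Proof.* Put $w=\sum\tau_{j,b}w_{j,b}$. Let $P_j(\zeta)$ be monic polynomials of degree $d_j$, and collect their lower coefficients in a small vector $\chi\in\mathbb C^d$. Weierstrass division, by the Cauchy integral over $|\zeta|=1/(2q)$, gives
$$\varphi_j(c_j+\zeta,w)=P_j(\zeta)H_j(\zeta,\tau,\chi)+G_j(\zeta,\tau,\chi),\qquad\deg_\zeta G_j<d_j.$$
The functions $H_j$ and $G_j$ are holomorphic and moderate on a polydisc of appreciable radius. The value $H_j(0,0,0)$ is appreciable.

At $(\tau,\chi)=0$, the coefficients of $G=(G_j)$ are negligible, and $\partial_\tau G$ has a moderate inverse by Lemma 4.2. The contraction principle solves $G=0$ for $\chi$ in a ball of appreciable radius. The solution $\tau(\chi)$ is continuous, is real for real $\chi$, and satisfies $|\tau(\chi)|\le e^{o(q)}|\chi|+e^{-cq}$.

Choose a small appreciable $\varrho$, and then shrink the ball, so that the following hold:

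- $|w|_h\to0$;
- for $|\zeta|\le\varrho$, (4.3) holds and $H_j$ is appreciable;
- all $\varrho$-free segments of length $\le4\ell$ remain regular for $A^w$, by (R3).

A segment of length $\le4\ell$ has at most one point of the form $c_j+\zeta$ with $|\zeta|<\varrho$. By (R1), (R2) and (4.3), such a segment is regular whenever $P_j(\zeta)$ is appreciable.

For a sufficiently small appreciable $r$, take
$$P_j(\zeta)=(\zeta-\xi_j)^{d_j\bmod2}(\zeta^2+t^2)^{\lfloor d_j/2\rfloor},\qquad|\xi_j|\le r,\quad0\le t\le r.$$
The choice $t=r$ defines $B^\xi$, which has the stated simple critical system.

Join $A$ to $B^0$ as follows. First move $\tau$ linearly from $0$ to the negligible vector $\tau(0)$. Then increase $t$ from $0$ to $r$ with $\xi=0$. Every cocycle on this path has the critical system $(c_1,\dots,c_M)$. Corollary 3.4 gives $N(B^0)\approx N(A)$. ∎

Apply Lemma 3.3 to $B^0$. The signs sum to zero, so $\#\mathcal O$ is even, and
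$$\sum_{j\in\mathcal O}s_jc_j\approx(\kappa-k)\alpha\pmod 1,\qquad|\kappa-k|\le\sigma_0q.$$
If $\mathcal O$ is empty, this forces $\kappa=k$. Then $B^0$ is uniformly hyperbolic with $N(B^0)=k\alpha$, and we are done. The case $\#\mathcal O=2$ contradicts (4.1).

We discard the indices outside $\mathcal O$, and assume from now on that $M=\#\mathcal O=2m\ge4$.

## 5. Removing the critical points

**Definition.** An *admissible family* at scale $\ell$ consists of a bounded connected open set $\Omega\subset\mathbb R^M$, a continuous family of perturbations $B^\tau$ for $\tau\in\overline\Omega$, a continuous map $c:\overline\Omega\to\mathbb R^M$, and an open cube $K$ with centre $c^0$ and appreciable radius $r<1$. We require:

- **(A1)** $c(\tau)$ mod 1 is a simple critical system for $B^\tau$.
- **(A2)** $c(\overline\Omega)\subset\overline K$, $c(\partial\Omega)\subset\partial K$, and $c$ has nonzero Brouwer degree over $K$.
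- **(A3)** $N(B^\tau)-N(A)\approx-\sum_js_j(c_j(\tau)-c_j^0)$.

Proposition 4.3 and Corollary 3.4 provide such a family. Let $\Pi$ be the hyperplane $\sum s_j(y_j-c_j^0)=0$. By Lemma 3.3 and (A3),
$$\sum_js_jc_j^0\approx\kappa_0\alpha\pmod1\quad\text{for some integer }\kappa_0=O(\ell).\tag{5.1}$$

We can *restrict* an admissible family to any cube $K'\subset K$ of appreciable radius whose centre is negligibly close to $\Pi$. To do so, replace $\Omega$ by a component of $c^{-1}(K')$ on which the degree is nonzero. Also, any continuous map $\tilde c\approx c$ has nonzero degree over the points of $K$ at appreciable distance from $\partial K$.

Number the points so that $s_{2i-1}=1$ and $s_{2i}=-1$. Call the family *ready* if there are a moderate denominator $Q_*$ and integers $n_1,\dots,n_{m-1}$ with
$$\ell+\sum_{i<m}|n_i|=o(Q_*),\qquad\|c^0_{2i}-c^0_{2i-1}-n_i\alpha\|_{\mathbb T}\le\frac r{10M}\quad(i<m).$$

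**Proposition 5.1.** *A ready family contains a uniformly hyperbolic cocycle with $N=k\alpha$ mod 1.*

*Proof.* Unless stated otherwise, sizes refer to scale $\ell$.

*Choice of a target.* Put $n_m=-\kappa_0-\sum_{i<m}n_i$. Let $\delta_i$ be the smallest representative of $n_i\alpha-(c_{2i}^0-c^0_{2i-1})$ mod 1. By (5.1), $\sum\delta_i\approx0$ and $|\delta_i|\le r/10$ for all $i$. For $|t_i|\le r/10$ put
$$y_{2i-1}=c_{2i-1}^0+t_i,\qquad y_{2i}=c_{2i}^0+t_i+\delta_i.$$
Then $y$ is negligibly close to $\Pi$, and $y_{2i}=y_{2i-1}+n_i\alpha$ mod 1.

Choose a scale $\ell_*$ with $\ell+\sum|n_i|=o(\ell_*)$ and $\ell_*=o(Q_*)$. Choose the $t_i$ successively so that the points $y_{2i-1}+n\alpha$, for $i\le m$ and $|n|\le10\ell_*$, are $\varrho_*$-separated, where
$$\varrho_*=\min\big(1/(2Q_*),\,r/(C\ell_*)\big).$$
This is possible for large fixed $C$, because each step excludes a set of measure $O(\ell_*\varrho_*)$. The number $\varrho_*$ is appreciable.

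Restrict to a cube centred at $y$ with a sufficiently small appreciable radius $\varrho=o(\varrho_*)$. Since $c$ takes the value $y$, (C1) gives $|n_i|>8\ell$. After exchanging the two indices in a pair if necessary, we may assume $n_i>0$.

*Exact alignment.* Fix a pair. Put $n=n_i$ and $I=[y_{2i-1}-10\varrho,\,y_{2i-1}+10\varrho]$. For $x\in I$, the segments $[-5\ell_*,0]$, $[0,n]$ and $[n,5\ell_*]$ are $\varrho_*/2$-free. Write $B_n(x)$ in the form (3.5), and define the slopes
$$u_-(x)=B_{\ell_*}(x-\ell_*\alpha)\,S(y_{2i-1}-\ell_*\alpha)^\perp,\qquad v_+(x)=B_{\ell_*}(x+n\alpha)^{-1}\,U(y_{2i}+\ell_*\alpha)^\perp.$$
Put $f_0=u_--v$ and $f_1=u-v_+$. Since $\ell_*$ is moderate, Lemmas 3.1 and 3.2 give, in $C^1(I)$,
$$f_0\approx u_{2i-1}-v_{2i-1},\qquad f_1\approx(u_{2i}-v_{2i})(\cdot+n\alpha).$$
By (3.4), $f_0$ and $f_1$ are strictly monotone in opposite directions, and each has one zero in $I$.

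Let $\tilde c_{2i-1}(\tau)$ be the zero of $f_0$. Let $\tilde c_{2i}(\tau)$ be the zero of $f_1$ plus $y_{2i}-y_{2i-1}$. Doing this for every pair defines a continuous map $\tilde c\approx c$. By the degree property, $\tilde c(\tau)=y$ for some $\tau$. Put $B=B^\tau$.

*Hyperbolicity.* For this $B$, the functions $f_0$ and $f_1$ vanish at the same point. So $f_0f_1\le0$ on $I$, and
$$|B_n(x)u_-(x)-v_+(x)|=\Big|f_1-\frac{a^2}{f_0}\Big|\ge a^2\ge e^{-Cn}=e^{-o(\ell_*)}.$$
Since $v_+$ is bounded, the angle between these two lines is appreciable at scale $\ell_*$.

At that scale, $[-5\ell_*,n]$ and $[n,5\ell_*]$ are regular, by Lemma 3.1 and (R1). By (3.2), their lines $U$ and $S$ at $x+n\alpha$ are negligibly close to $B_nu_-$ and $v_+$. By (R2), the whole segment $[-5\ell_*,5\ell_*]$ at $x$ is regular.

Every segment of length $\le4\ell_*$ is either $\varrho$-free or contained in one of these segments. In both cases it is regular at scale $\ell_*$. So $B$ has an empty critical system at that scale. It is therefore uniformly hyperbolic, and $N(B)=\kappa\alpha$ mod 1 with $\kappa=O(\ell_*)=o(Q_*)$.

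*The label.* By (A3), $\|(\kappa-k)\alpha\|_{\mathbb T}$ is negligible at scale $\ell$. If $\kappa\ne k$, it is at least $1/(2Q_*)$, which is appreciable. Hence $\kappa=k$. ∎

It remains to find a ready family. Call a scale *Liouville* if there are consecutive denominators $p<Q$ with $p$ moderate and $1/Q$ negligible. The next lemma carries a family past such a pair.

**Lemma 5.2.** *Take an admissible family at a Liouville scale $\ell$. Suppose that, for some appreciable $\zeta$,*
$$\|p(y_i-y_j)\|_{\mathbb T}\ge\zeta\qquad(y\in\overline K,\ i\ne j).$$
*Then there is an admissible family at a scale $\ell'\in[Q^{1/2},\zeta Q]$, with the same signs. Its cube has radius $r/2$, and its centre differs from $c^0$ by an amount that is negligible at scale $\ell$.*

*Proof.* Unless stated otherwise, sizes refer to scale $\ell$. Let $\beta$ be the smallest representative of $p\alpha$ mod 1. It is negligible, so (C1) gives $p>8\ell$. Put
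$$\varrho_1=\tfrac1{100}\min(\varrho_0,\zeta/p),\qquad n_1=\Big\lfloor\frac{\varrho_1}{2|\beta|}\Big\rfloor,\qquad\ell'=n_1p,\qquad\varrho=\varrho_1/\ell.$$
Then $Q^{1/2}\le\ell'\le\zeta Q/100$ and $p=o(\ell')$. Write $c_j=c_j(\tau)$.

*Step 1: orbits.* For $i\ne j$ and $|n|\le8\ell'$ we have
$$p\|c_i-c_j+n\alpha\|_{\mathbb T}\ge\zeta-|n\beta|\ge\zeta/2.\tag{5.2}$$
So a segment of length $\le8\ell'$ comes within $\varrho$ of at most one $c_j$.

Suppose two such visits are $n=n_0+tp$ steps apart, with $0\le n_0<p$. Then $\|n_0\alpha\|_{\mathbb T}\le2\varrho+8n_1|\beta|<1/(2p)$, so $n_0=0$. It follows that $|t\beta|\le2\varrho$, and so $n=o(\ell')$.

The segment thus consists of at most two $\varrho$-free pieces and one piece of length $o(\ell')$. By Lemma 3.1, the free pieces are regular at scale $\ell'$.

*Step 2: a Jacobi matrix.* Fix $j$. For $|x-c_j|\le2\varrho_1$, the segment $[0,p]$ at $x$ is free. Write $B_p(x)$ in the form (3.5), and put $f(x)=u(x-\beta)-v(x)$. On $[c_j-\varrho_1,c_j+\varrho_1]$ we have $s_jf'\ge\lambda$ and $f(c_j)\approx0$. Extend $f$ from this interval to $\mathbb R$ with slope $s_j\lambda$, and extend $a$ by constants.

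Put $f_n=f(x+n\beta)$ and $a_n=a(x+n\beta)$, and define
$$(J(x)\psi)_n=a_{n-1}\psi_{n-1}+f_n\psi_n+a_n\psi_{n+1}.$$
If $J(x)\psi=0$, then $t_n=-a_n\psi_{n+1}/\psi_n$ satisfies $t_{n+1}=f_{n+1}-a_n^2/t_n$. So for $|n|\le n_1$ and $x\approx c_j$, the slopes $t_n+v(x+n\beta)$ form an orbit of $B_p$.

The operator $J(x)$ on $\ell^2(\mathbb Z)$ is self-adjoint, with discrete simple spectrum. This remains true when its off-diagonal part is multiplied by any number in $[0,1]$. Following the eigenvalues from the diagonal case, we can write them as $E(x+n\beta)$, $n\in\mathbb Z$, with $|E-f|\le2\sup a$.

The Lipschitz constant of $a$ is negligible. Hence $s_j(J(x')-J(x))\ge\frac\lambda2(x'-x)$ for $x'>x$, and $s_jE$ increases with slope at least $\lambda/2$.

Let $c_j'$ be the zero of $E$. It depends continuously on $\tau$, and $c_j'\approx c_j$. Moreover $0$ is an eigenvalue of $J(c_j')$, and
$$\operatorname{dist}(0,\operatorname{spec}J(x))\ge\tfrac\lambda2|x-c_j'|\qquad\text{for }|x-c'_j|\le|\beta|/2.\tag{5.3}$$

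*Step 3: the new angle.* Let $|x-c_j'|\le|\beta|/2$. By Step 1, the segments $[-4\ell',0]$ and $[0,4\ell']$ at $x$ are regular at scale $\ell'$. Let $\widehat U$ and $\widehat S$ denote the lines $U$ and $S$ at that scale.

Let $\psi^\pm$ be the solutions of $J(x)\psi=0$ that decay at $\pm\infty$. For $|n|\ge n_1$ the numbers $f_n$ are appreciable. So the continued fractions for these solutions give $t_{-n_1}\approx f_{-n_1}$ for $\psi^-$, and $t_{n_1}\approx0$ for $\psi^+$.

Thus the line of $\psi^-$ at time $-\ell'$ makes an appreciable angle with $S$, and the line of $\psi^+$ at time $\ell'$ makes an appreciable angle with $U$. By Step 1 and Lemma 3.1, both are expanded by $e^{L\ell'-o(\ell')}$ on the way to time $0$. By (3.2), at time $0$ they agree with $\widehat U(x)$ and $\widehat S(x)$ up to errors that are negligible at scale $\ell'$.

At $x=c_j'$ the two lines coincide. For other $x$, normalize $(\psi_0^\pm,\psi_1^\pm)$ to be unit vectors. We have
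$$|J(x)^{-1}(n,n)|=\frac{|\psi_n^-\psi_n^+|}{a_0|\psi_0^-\psi_1^+-\psi_1^-\psi_0^+|}\qquad(n=0,1).$$
If the two unit vectors are nearly parallel, one of the two numerators is at least $1/4$. So (5.3) shows that their angle is at least $c\lambda|x-c_j'|$. Passing back to the original coordinates distorts angles by at most $e^{Cp}=e^{o(\ell')}$. Therefore
$$|\widehat U(x)-\widehat S(x)|\ge e^{-o(\ell')}|x-c_j'|-e^{-c\ell'},\qquad|\widehat U(c_j')-\widehat S(c_j')|\le e^{-c\ell'}.\tag{5.4}$$
Take $x=c_j'+e^{-\eta\ell'}$ with a small fixed $\eta$, and apply Taylor's formula. It follows that $(\widehat U-\widehat S)'(c_j')$ is appreciable at scale $\ell'$.

*Step 4: admissibility.* Condition (C1) for $c'$ at scale $\ell'$ follows from (5.2) and $8\ell'<Q$.

For (C2), take a segment of length $\le4\ell'$ that is free for the new system. By Step 1 and (R1), it is regular unless it comes within $\varrho$ of some $c_j$ at least $c\ell'$ steps from both ends. In that case, a further $o(\ell')$ steps forwards or backwards reach an interior point within $|\beta|/2$ of $c_j'$. There (5.4) and (R2) give regularity. So $c'$ is a simple critical system at scale $\ell'$, with some signs $s_j'$.

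By Corollary 3.4, the oscillation of $N(B^\tau)+\sum s_j'c_j'(\tau)$ is negligible at scale $\ell'$. Comparing with (A3), we see that $\sum(s_j-s_j')c_j(\tau)$ has negligible oscillation. Since $c(\Omega)\supset K$, we get $s_j'=s_j$.

Hence (A3) holds for $c'$ at scale $\ell'$, with a centre $\approx c^0$. Take the cube of radius $r/2$ about this centre, and a component of its preimage under $c'$ on which the degree is nonzero. ∎

**Proposition 5.3.** *There is a ready family.*

*Proof.* At a scale that is not Liouville, every moderate number is exceeded by a moderate denominator. Every admissible family at such a scale is ready: take a moderate denominator $Q_1>20M/r$, choose $0\le n_i<Q_1$, and take a moderate denominator $Q_*>\ell^2Q_1$. So it suffices to treat the case where the first two scales below are both Liouville.

Since $M\ge4$, we can fix distinct integers $\omega_1,\dots,\omega_M$ with $\sum s_j\omega_j=0$.

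*First passage.* Put $\zeta=r/\ell$. Consider $y=c^0+t\omega\in\Pi$ with $|t|\le r/(2\max|\omega_j|)$. The set of such $t$ for which $\|p(y_i-y_j)\|_{\mathbb T}<2\zeta$ for some $i\ne j$ has measure $O(\zeta)=o(r)$. Choose $t$ outside this set, restrict to the cube of radius $\zeta/(2p)$ about $y$, and apply Lemma 5.2.

We obtain a family at a scale $\ell'$ at which $Q$ is moderate. Its radius $r'$ is appreciable at scale $\ell$, so $r'Q\to\infty$.

*Second passage.* Let $p'<Q'$ be the pair of denominators that makes $\ell'$ Liouville. Then $p'\ge Q$, so $r'p'\to\infty$. Let $c^0$ and $\Pi$ now refer to the new family.

Multiplying (5.1) by $p'$ shows that $\sum s_jp'c_j^0$ is negligibly close to an integer, at scale $\ell'$. So within $O(1/p')$ of $c^0$ there is a point $b\in(\frac1{p'}\mathbb Z)^M$ that is negligibly close to $\Pi$. Put $\zeta'=1/\ell'$. Restrict to the cube of radius $\zeta'/(2p')$ about $b+2\zeta'\omega/p'$, and apply Lemma 5.2 with $\zeta'$.

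We obtain a family at a scale $\ell''=o(Q')$ at which $Q'$ is moderate. Its radius $r''$ satisfies $r''Q'\to\infty$, and its centre is within $O(\zeta'/p')$ of $b$.

Each $b_j$ is within $1/Q'$ of $n\alpha$ mod 1 for some $0\le n<p'$. Adding $p'$ to $n$ moves $n\alpha$ by a step of size between $1/(2Q')$ and $1/Q'$. So each coordinate of the centre is within $1/Q'$ of some $n\alpha$ with $|n|=O(p'+\zeta'Q')=o(Q')$. The family is therefore ready, with $Q_*=Q'$. ∎

Propositions 5.1 and 5.3 prove Theorem B when $L(A)>0$.

## 6. The critical case

Write $L(A,y)=L(A(\cdot+iy))$. We use the following results of Avila [A1]. The function $y\mapsto L(A,y)$ is convex and piecewise affine, with slopes in $2\pi\mathbb Z$. If it is positive at $y$, then it is affine near $y$ exactly when $A(\cdot+iy)$ is uniformly hyperbolic. In that case the invariant splitting is holomorphic, $L(\cdot,y)$ is real analytic in the cocycle, and the slope is locally constant in the cocycle.

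Since $A$ is real, $L(A,y)$ is even in $y$. So if $L(A)=0$, then $L(A,y)=2\pi m|y|$ for small $y$, with an integer $m\ge0$. This section treats $m\ge1$. Nothing in it depends on $\nu$.

**Proposition 6.1.** *If $m\ge1$, there are real trigonometric polynomials $w$ with $|w|_h$ arbitrarily small, $N(A^w)=N(A)$ and $L(A^w)>0$.*

Theorem B then follows in this case by applying §§3–5 to $A^w$.

*Proof.* For small $\operatorname{Im}z>0$, let $\Xi(z)\in sl(2,\mathbb C)$ act as $1$ on the unstable line and as $-1$ on the stable line. It is holomorphic, and $A\Xi A^{-1}=\Xi(\cdot+\alpha)$. For real analytic $Y:\mathbb T\to sl(2,\mathbb R)$ and small $y>0$, put
$$\Lambda(Y):=\frac d{dt}L(Ae^{tY},y)\Big|_{t=0}=\frac12\operatorname{Re}\int\operatorname{tr}(Y\Xi)(x+iy)\,dx.$$
This does not depend on $y$. It vanishes on coboundaries $\partial V=A^{-1}V(\cdot+\alpha)A-V$.

Let $\mathcal C$ be the open cone of those $Y\in sl(2,\mathbb R)$ with $\det(\psi,Y\psi)>0$ for all $\psi\ne0$. It is one of the two components of $\{\det>0\}$, and $X\in\overline{\mathcal C}$. A nonzero element of $sl(2,\mathbb R)$ that is trace-orthogonal to an element of $\mathcal C$ has negative determinant.

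*Step 1: $\Lambda$ takes both signs on $\mathcal C$-valued functions.* Suppose not. Changing the sign of $\Xi$ if necessary, assume $\Lambda\ge0$ on these functions. For constant $Y\in\mathcal C$ put $g=\operatorname{tr}(Y\Xi)$. The functional $w\mapsto\operatorname{Re}\int(wg)(x+iy)\,dx$ is nonnegative on positive trigonometric polynomials, so it is given by a positive measure.

Let $H$ be the Herglotz transform of this measure. It is holomorphic and periodic on the upper half-plane, with $\operatorname{Re}H\ge0$. Comparing Fourier coefficients gives $g=H+g_0$, where $g_0$ is holomorphic near $\mathbb R$ and purely imaginary on $\mathbb R$.

Hence $\Xi$ has boundary values $\Xi_1+i\Xi_2$ almost everywhere, with $\Xi_1,\Xi_2$ real and $\operatorname{tr}(Y\Xi_1)\ge0$ for all $Y\in\mathcal C$. This implies $\det\Xi_1\ge0$. From $\det\Xi=-1$ we get $\det\Xi_2=1+\det\Xi_1>0$ and $\operatorname{tr}(\Xi_1\Xi_2)=0$. So $\Xi_1=0$ and $\Xi_2\in\pm\mathcal C$. By ergodicity, the sign is almost everywhere constant.

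The boundary values of $H$ are thus purely imaginary, with imaginary part bounded on one side. After adding an imaginary constant to $H$, the bounded harmonic function $\arg H$ has almost everywhere constant boundary values. So $H$ is constant.

Therefore $\Xi$ extends holomorphically across $\mathbb R$, and $\Xi_2$ is an invariant analytic complex structure. Then $A$ is analytically conjugate to a cocycle of rotations that is homotopic to a constant. This gives $m=0$, a contradiction.

*Step 2: every analytic $Y$ has the form $wX+\partial V$.* Let $\mathcal V(x)$ be the span of the matrices $X_n(x)=A_n(x)^{-1}XA_n(x)$, $n\in\mathbb Z$. Its dimension is invariant and lower semicontinuous, hence constant. By (H1) or (H2) it is at least 2.

Suppose it equals 2. Then $\mathcal V(x)$ meets $\mathcal C$, so its orthogonal complement is spanned by a matrix of negative determinant. The eigenlines of that matrix form an invariant analytic pair of real lines. On a finite cover, $A_2$ is then analytically conjugate to a real diagonal cocycle. This again gives $m=0$.

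So finitely many of the $X_n$ span $sl(2,\mathbb R)$ at every point. We can therefore write $Y=\sum w_nX_n$ with real analytic $w_n$. Each term differs from $w_n(\cdot-n\alpha)X$ by a coboundary.

*Step 3.* By Steps 1 and 2 and Fourier truncation, there are real trigonometric polynomials $w_\pm$ and analytic $V_\pm$ such that $Y_\pm=w_\pm X+\partial V_\pm$ is $\mathcal C$-valued and $\pm\Lambda(w_\pm X)>0$.

The cocycle $A^{tw_\pm}$ is conjugate, by a map close to the identity, to $Ae^{tY_\pm+O(t^2)}$. By monotonicity, $N(A^{tw_+})\ge N(A)\ge N(A^{-tw_-})$ for small $t>0$. So some $w$ on the segment from $tw_+$ to $-tw_-$ satisfies $N(A^w)=N(A)$.

On this segment $\Lambda(wX)\ge ct$. Fix a small $y>0$. By convexity and local constancy of the slope,
$$L(A^w)\ge L(A^w,y)-2\pi my=L(A^w,y)-L(A,y)\ge ct-O(t^2)>0.\qquad∎$$

## 7. The subcritical case

Finally suppose $m=0$. By Furman's theorem and the maximum principle, there is a fixed $y_0>0$ with
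$$\sup_{|\operatorname{Im}z|\le y_0}\|A_n(z)\|\le e^{o(|n|)}.\tag{7.1}$$

We work at scale $q$. A periodic or antiperiodic function is *tame* if it is holomorphic and moderate on some fixed strip. Fourier expansion and Jensen's formula give the following facts.

- A tame function that is negligible on $\mathbb R$ is negligible on a fixed strip.
- A tame periodic function can be approximated, to any given appreciable accuracy, by a Fourier truncation of degree $o(q)$.
- A tame periodic $g$ satisfies $g\approx\int g+\phi(\cdot+\alpha)-\phi$ for some tame $\phi$. If $g(\cdot+\alpha)\approx g$, then $g\approx\int g$.
- A tame function that is appreciable at some real point has $o(q)$ real zeros per period. Hence a tame real $SL_2$-valued function has degree $o(q)$.

**Lemma 7.1.** *There are $\theta\in\mathbb R$ and a tame $F:\mathbb T\to\mathbb C^2$ such that $AF\approx e(\theta)F(\cdot+\alpha)$ and $|F|$ is appreciable throughout a fixed strip.*

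*Proof.* Let $G$ be the operator $F\mapsto(AF)(\cdot-\alpha)$, acting on Fourier coefficients. Its powers have the block entries $G^j(i,l)=e(-ij\alpha)\widehat{A_j}(i-l)$, where $i,j,l\in\mathbb Z$.

By (7.1), the spectrum of $G$ on $\ell^\infty(\mathbb Z,\mathbb C^2)$ lies on the unit circle, so it consists of approximate eigenvalues. Translating a sequence multiplies its approximate eigenvalue by a number of modulus one. By translating and taking limits, we obtain $\theta$ and $\psi$ with
$$G\psi=e(\theta)\psi,\qquad|\psi_0|=\sup_i|\psi_i|=1.$$

*Step 1: cofactors.* Let $G_n$ be the restriction of $G$ to $[1,n]$, and put $\gamma=2\pi y_0$. We claim that, uniformly for $|z|=1$,
$$|\operatorname{adj}(z-G_n)(i,l)|\le e^{o(n)-\gamma|i-l|}.\tag{7.2}$$
Conjugating $G$ by the weights $e^{\pm\gamma l}$ replaces $A$ by its restriction to a boundary line of the strip. So it suffices to prove $\|\operatorname{adj}(z-G_n)\|\le e^{o(n)}$ for these two cocycles. For each of them, $G$ has spectral radius at most 1 on $\ell^2$.

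Fix $\delta>0$ and let $|z|=e^\delta$. Put $P(t)=\sum_{j=1}^J(t/z)^j/j$, with a fixed $J$ so large that $\|(1-G/z)e^{P(G)}-1\|\le\delta$. The entries of $G$ decay exponentially off the diagonal. So the commutator of $G$ with the projection onto $[1,n]$ has trace norm $O(1)$.

Put $T=(1-G_n/z)e^{P(G_n)}$. It follows that $T-1$ has trace norm at most $2\delta n+O(1)$, and so $\|\operatorname{adj}T\|\le e^{2\delta n+O(1)}$.

Since $\alpha$ is irrational, $\operatorname{tr}G_n^j=O(1)$ for $1\le j\le J$. So $\det e^{-P(G_n)}=O(1)$. From
$$\operatorname{adj}(1-G_n/z)=\det\big(e^{-P(G_n)}\big)\,e^{P(G_n)}\operatorname{adj}T$$
we get $\|\operatorname{adj}(z-G_n)\|\le e^{4\delta n+O(1)}$ on $|z|=e^\delta$. The maximum principle proves the claim.

*Step 2: localization.* The polynomial $D(z)=\det(z-G_n)$ is monic of degree $2n$, so $\int\log|D(e(t))|\,dt\ge0$. By (7.2), $|D|\le e^{o(n)}$ on the unit circle. Hence
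$$\mathcal B=\{t\in\mathbb T:|D(e(t))|<e^{-\gamma n/20}\}$$
has measure tending to zero as $n\to\infty$. It consists of at most $2n$ arcs.

Choose $n=o(q)$, with $n/q\to0$ so slowly that $|\mathcal B|=o(n/q)$. Then at most $3n$ integers $l$ with $|l|<q/2$ satisfy $\theta+l\alpha\in\mathcal B$.

Call a site *good* if it lies in the middle half of some interval $l+[1,n]$ with $\theta+l\alpha\notin\mathcal B$. A site that is not good accounts for about $n/2$ exceptional values of $l$. So the sites in $[-q/3,q/3]$ that are not good lie in at most seven intervals of length $2n$. There are therefore a fixed $\sigma\in(0,\frac1{30})$ and $K=o(q)$ such that all sites with $K<|i|<2\sigma q$ are good.

The restriction of $G$ to $l+[1,n]$ is $e(-l\alpha)G_n$. So at a good site, (7.2) and Cramer's rule give
$$|\psi_i|\le e^{\gamma n/20+o(n)}\sum_{|j-i|\ge n/4}e^{-\gamma|i-j|}|\psi_j|\le\tfrac12\sup_je^{-\gamma|i-j|/2}|\psi_j|.$$
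It follows that $|\psi_i|\le e^{-\gamma d(i)/2}$, where $d(i)$ is the distance from $i$ to the complement of $\{K<|i|<2\sigma q\}$. Hence $F(x)=\sum_{|j|\le\sigma q}\psi_je(jx)$ is tame and satisfies $AF\approx e(\theta)F(\cdot+\alpha)$.

*Step 3: lower bound.* On each horizontal line, $\max|F|\ge|\psi_0|=1$. By Bernstein's inequality, $|F|\ge\frac12$ on an interval of length $4/q$ in that line. Every orbit meets this interval within $q$ steps. By (7.1) and the approximate invariance of $F$, the length $|F|$ is appreciable on a fixed strip. ∎

**Lemma 7.2.** *There are a tame real $SL_2$-valued $Z$ of degree $k$, with $Z(x+1)=\pm Z(x)$, and a moderate real number $b$ such that*
$$Z(\cdot+\alpha)^{-1}AZ\approx\pm P,\qquad P=\begin{pmatrix}1&b\\0&1\end{pmatrix}.$$

*Proof.* Write $F^*(z)=\overline{F(\bar z)}$, and extend real and imaginary parts holomorphically, so that $\operatorname{Re}F=(F+F^*)/2$.

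Any tame $F$ with $|F|$ appreciable on a strip has a tame companion $H$ with $\det(F,H)=1$. To see this, put $H_0=(-\overline{F_2},\overline{F_1})/|F|^2$. Then $\bar\partial H_0=\phi F$ for a moderate periodic function $\phi$. Solve $\bar\partial\chi=\phi$ by the Cauchy transform on an annulus, and put $H=H_0-\chi F$. If $F$ is real, we may replace $H$ by $\operatorname{Re}H$.

We first make the vector $F$ of Lemma 7.1 real. The function $\Delta=\det(F,F^*)$ is almost invariant, so it is negligibly close to a constant.

*Suppose this constant is appreciable.* Normalize $(\operatorname{Re}F,\pm\operatorname{Im}F)$ to have determinant one. This tame matrix has degree $o(q)$, and it conjugates $A$ to the rotation by $\pm2\pi\theta$ up to a negligible error. Since $N(A)=k\alpha$, we get $2\theta\approx j\alpha$ mod 1 with $j=o(q)$. Replace $F$ by $\operatorname{Re}(e(jx/2)F)$.

*Suppose the constant is negligible.* Then $F^*\approx gF$ with $g=\det(F^*,H)$ tame. We have $|g|\approx1$ on $\mathbb R$ and $g(\cdot+\alpha)\approx e(2\theta)g$. The points $j\alpha$ with $|j|<q/2$ are $1/(2q)$-separated, so $g\approx\hat g_je(jx)$ for a single $j$. Since $|\hat g_j|\approx1$, we get $j=o(q)$ and $2\theta\approx j\alpha$ mod 1. Replace $F$ by $\operatorname{Re}(\hat g_j^{1/2}e(jx/2)F)$.

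In both cases the new $F$ is real and tame, is periodic or antiperiodic, has appreciable length on a strip, and satisfies $AF\approx\pm F(\cdot+\alpha)$.

Let $H$ be its real companion. Then $Z=(F,H)$ gives the stated form with a tame function in place of $b$. Adding a tame multiple of $F$ to $H$ replaces that function by its mean.

A negligible perturbation of $P$ has negligible rotation number, because a constant diagonal conjugation brings it negligibly close to the identity. So $(\deg Z)\alpha\approx k\alpha$ mod 1. Since $\deg Z=o(q)$, we conclude that $\deg Z=k$. ∎

*End of the proof of Theorem B.* Put $Y=Z^{-1}XZ$ and $Y_w=\int wY$. Let $w$ be a real trigonometric polynomial of degree $o(q)$ and moderate size, so that $|w|_h$ is moderate.

The triangular system $P^{-1}V(\cdot+\alpha)P-V\approx wY-Y_w$ has a real tame solution $V$. For small appreciable $t$, conjugation by $Ze^{tV}$ turns $A^{tw}$ into
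$$\pm Pe^{tY_w}+O(\Theta t^2).\tag{7.3}$$
Here and below, $\Theta$ denotes moderate quantities that do not depend on $t$.

It suffices to choose $w$ so that, for all sufficiently small appreciable $t$ of one sign, (7.3) strictly preserves a constant cone. Then $A^{tw}$ is uniformly hyperbolic with $N=(\deg Z)\alpha=k\alpha$, and we can arrange $|tw|_h\to0$.

We will use the following observation. If a real vector function $\Psi$ has appreciable length and $A\Psi\approx\pm\Psi(\cdot+\alpha)$, then $\int\det(\Psi,X\Psi)$ is positive and appreciable. Under (H2) this is clear. Under (H1) it holds because $\Psi$ and $A\Psi$ cannot both be nearly vertical.

*Case 1: $b$ is appreciable.* Take $w=1$. The lower left entry of $Y_1$ is $\eta=\int\det(F,XF)$, which is appreciable. Also $\operatorname{tr}(Pe^{tY_1})=2+tb\eta+O(\Theta t^2)$.

For $tb>0$, the constant matrix in (7.3) thus has real eigenvalues separated by at least $|t|^{1/2}/\Theta$. It is diagonalized with condition number at most $\Theta|t|^{-1/2}$. In the diagonalizing coordinates the error is $O(\Theta|t|^{3/2})$, so a constant cone is preserved for small $t$.

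*Case 2: $b$ is negligible.* The observation applies to $Z\psi$ for every constant unit vector $\psi$. So the quadratic form $\det(\psi,Y_1\psi)$ has an appreciable positive lower bound on unit vectors. Hence a moderate constant conjugation turns $Y_1$ into a nonzero antisymmetric matrix.

Next, $Y(\cdot+\alpha)\approx Z^{-1}(A^{-1}XA)Z$. By (H1) or (H2), the matrices $X$ and $A^{-1}XA$ are uniformly independent on some fixed interval. So $|Y(x)\wedge Y(x+\alpha)|$ is appreciable there. The Euclidean Gram operator $\mathcal G=\int Y\otimes Y$ on $sl(2,\mathbb R)$ therefore has at least two appreciable eigenvalues.

In the span of two corresponding eigenvectors, choose a unit vector $Y_*$ with $\operatorname{tr}(Y_1\,\mathcal GY_*)=0$. Put $w=\langle Y,Y_*\rangle$. Then $Y_w=\mathcal GY_*$ has appreciable norm, and the conjugation above makes it symmetric. So $-\det Y_w$ is positive and appreciable. This remains true after truncating $w$ at a suitable degree $o(q)$.

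The matrix $e^{tY_w}$ now has real eigenvalues separated by at least $|t|/\Theta$, and it is diagonalized with moderate condition number. The error $O(\Theta t^2)$ again leaves a constant cone invariant for small $t$. This completes the proof of Theorem B. ∎
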